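\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,enumerate,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[equation]{Remarks}

\begin{document}

\title{Scott's problem on directions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1982, Ungar proved that $n$ non-collinear points in the plane determine at least $n-1$ directions. We show that $n$ points spanning $\R^d$ determine at least $(d-1)(n-d)-C$ directions, where $C$ depends on neither $n$ nor $d$. For every odd $n>2d$ this is best possible up to the value of $C$. The main step is an exact induction on the dimension, valid in all large dimensions. It reduces the determination of the best constant to a bounded range of dimensions.
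\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In~\cite{Sco}, Scott asked for the least number of directions determined by $n$ points spanning the plane, or spanning space. Ungar~\cite{Ung} settled the planar question. In $\R^3$, Pach, Pinchasi and Sharir~\cite{PPS07} proved the bounds $2n-5$ for odd $n$ and $2n-7$ for even $n\ge 6$. For general $d$ the expected answer is $(d-1)n-O(d^2)$. A bound of this shape was conjectured by Blokhuis and Seress~\cite{BS}, and sets without three collinear points were studied in low dimensions in~\cite{BS,PPS04}. The best bound known to us for arbitrary sets in all dimensions is $dn/48$, due to Alon and Pinchasi~\cite{AP}. We prove the expected bound, with an error that is independent of both $n$ and $d$.

\medskip

As in~\cite{BS,AP}, we project to a space of one dimension less. The difficulty is that points collide. We show that collisions pay for themselves by producing further directions. The estimate behind this combines a median argument in the spirit of~\cite{Ung} with a planar lemma obtained from Saito's primitive vector field~\cite{Sai} for the symmetric group.

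\bigskip

A \emph{direction} is a one-dimensional linear subspace. For a finite set $X\subset\R^d$, let $D(X)$ be the number of directions spanned by differences of two distinct points of $X$. We say that $X$ \emph{spans} $\R^d$ if it lies in no affine hyperplane. Our first main result is the following.

\begin{theorem}\label{thm:main1}
There is an absolute constant $C$ such that, for all $d$ and $n$, every set $X$ of $n$ points spanning $\R^d$ satisfies
\[
D(X)\ \ge\ (d-1)(n-d)-C .
\]
\end{theorem}

Put $F(d,n):=(d-1)(n-d)+1$, and define the \emph{defect} in dimension $d$ by
\[
\Delta_d:=\sup\big\{F(d,|X|)-D(X)\ \big|\ X \text{ finite and spanning }\R^d\big\}.
\]
Theorem~\ref{thm:main1} says that the $\Delta_d$ are bounded above. Its uniformity in $d$ comes from our second main result, which has no error term.

\begin{theorem}\label{thm:main2}
There is an integer $d_0$ such that $\Delta_d\le\Delta_{d-1}$ for all $d\ge d_0$.
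\end{theorem}

\begin{remarks}
(i) A regular $2k$-gon with its centre, $k\ge2$, determines $2k$ directions. If a set $X'$ is symmetric about the origin and contains it, then adding $\pm e$, with $e$ outside its span, adds exactly $|X'|$ directions. Doing this $d-2$ times gives, for each odd $n>2d$, a spanning set with $F(d,n)$ directions. Deleting the origin gives, for each even $n\ge2d$, a spanning set with at most $F(d,n)+d-1$ directions. So Theorem~\ref{thm:main1} determines the minimum up to $O(1)$ in the first case and up to $O(d)$ in the second.

(ii) We do not compute $C$, and we do not decide whether $D(X)\ge F(d,|X|)$ always holds. By Theorem~\ref{thm:main2}, it would be enough to prove this for $d<d_0$.

(iii) The theorem is false over $\mathbb C$. The origin and the $N$-th roots of unity on the coordinate axes are $dN+1$ points with only $\binom d2N+d$ directions.

(iv) Since $|X-X|\ge 2D(X)+1$, we obtain $|X-X|\ge(2d-2)(|X|-d)-O(1)$ for spanning sets of every size. When $|X|$ is large in terms of $d$, Conlon and Lim~\cite{CL} have a stronger, sharp bound for difference sets.
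\end{remarks}

Section~\ref{sec:prelim} contains the estimates for projections and the results that we quote. In Section~\ref{sec:proof1} we show that each $\Delta_d$ is finite, by way of the stability result Theorem~\ref{thm:stab}, and deduce Theorem~\ref{thm:main1}. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:proof2}, independently of Section~\ref{sec:proof1}, in the more precise form of Theorem~\ref{thm:good}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a set of $n$ points spanning $\R^d$, and a \emph{flat} is an affine subspace.

\subsection{Projections}

A \emph{sheet} over a flat $W$ is a flat of dimension $\dim W+1$ that contains $W$ and a point of $X\setminus W$. Let $t_X(W)$ be the number of sheets, so that $t_X(W)\ge\codim W$. A direction not parallel to $W$ is parallel to at most one sheet. Joining one point of each sheet, chosen outside $W$, to the points of $X\cap W$ therefore gives
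\begin{equation}\label{eq:sheets}
D(X)\ \ge\ D(X\cap W)+t_X(W)\,|X\cap W| .
\end{equation}

Let $\delta$ be a direction of $X$, let $\pi:\R^d\to\R^{d-1}$ be the projection along $\delta$, and put $P:=\pi(X)$. The \emph{excess} of $\delta$ is $\eps:=n-|P|$. It is at most the number of pairs of points of $X$ that determine $\delta$. For $b\in P$ put
\[
\mu(b):=|X\cap\pi^{-1}(b)|,\qquad w(b):=\mu(b)-1 .
\]
We extend $\mu$ and $w$ additively to subsets of $\R^{d-1}$, so that $w(P)=\eps$. For a direction $\sigma$ of $P$, let $m(\sigma)$ be the number of directions of $X$ that project onto $\sigma$. Then $D(X)=1+\sum_\sigma m(\sigma)$. Since $|A-B|\ge|A|+|B|-1$ for finite non-empty sets of reals,
\begin{equation}\label{eq:pair}
m(\sigma)\ \ge\ \mu(b)+\mu(b')-1\qquad\text{if } b,b'\in P\text{ determine }\sigma .
\end{equation}
We also record the identity
\begin{equation}\label{eq:F}
F(d,n)=F(d-1,n-\eps)+(n-\eps)+(d-1)(\eps-2).
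\end{equation}

\begin{lemma}\label{lem:lift}
Let $\phi$ be an affine map. If a direction of $\phi(X)$ is determined by $s$ pairs of points of $\phi(X)$, then $X$ has a direction of excess at most $s$.
\end{lemma}

\begin{proof}
Let $v$ span the given direction, and write the pairs as $b_i-b_i'=h_iv$. Let $X_i$ and $X_i'$ be the fibres of $X$ over $b_i$ and $b_i'$. The directions of $X$ lying over $\R v$ correspond bijectively to the points of $\bigcup_i(X_i-X_i')/h_i$. Choose the point at which a generic linear form is largest. It is represented at most once in each of the $s$ sets.
\end{proof}

\begin{lemma}\label{lem:few}
Let $W$ be a flat of codimension $c$, and put $t:=t_X(W)$.
\begin{enumerate}[(i)]
\item If $c\ge2$ and $t<4c/3$, then $X$ has a direction of excess at most $2$.
\item If $c\ge3$, then $X$ has a direction whose excess is bounded in terms of $t$.
\end{enumerate}
\end{lemma}

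\begin{proof}
Project $\R^d$ onto $\R^c$ so that $W$ maps to $0$. The image $Q$ of $X$ lies on $t$ lines $\R r_1,\dots,\R r_t$, which span $\R^c$. By Lemma~\ref{lem:lift}, we may work with $Q$.

(i) The linear relations among the $r_i$ form a space of dimension $t-c<t/4$. So the relations with at most four terms are spanned by fewer than $t/4$ of them, and some vector, say $r_1$, occurs in none. Consequently, a difference of two points of $Q$ equal to $\alpha r_1+\beta r_2$ with $\alpha\beta\ne0$ must come from one point on $\R r_1$ and one on $\R r_2$. Take $hr_1,h'r_2\in Q\setminus\{0\}$ with $|h|$ maximal and $|h'|$ minimal. The direction of $hr_1-h'r_2$ is determined only by this pair and possibly by its negative.

(ii) Call one of the $t$ lines long if it has more than $M:=2t^2+2$ non-zero points of $Q$. If the long lines lie in a linear hyperplane, project along it. The image has between $2$ and $tM+1$ points, and Lemma~\ref{lem:lift} applies.

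Otherwise, by the Sylvester--Gallai theorem, two long lines $\R r_1$ and $\R r_2$ span a plane $\Pi$ containing no other long line. Exclude the directions of the $t$ lines, and the directions in which $\Pi$ meets the span of another pair of long lines. At most $t^2$ directions are excluded. Take $h'r_2\in Q\setminus\{0\}$ with $|h'|$ minimal. For some $hr_1\in Q$, with $|h|$ among the $t^2+1$ largest moduli occurring on $\R r_1$, the direction $\sigma$ of $hr_1-h'r_2$ is not excluded.

If a pair $h_1r_1,h_1'r_2$ determines $\sigma$, then $|h_1|\ge|h|$. So there are at most $M$ such pairs. Every other pair determining $\sigma$ involves the origin or a point on a line that is not long. There are at most $tM+1$ such points, and each belongs to at most $t$ such pairs.
\end{proof}

\subsection{The primitive vector field}

Up to a scalar, the primitive vector field of the symmetric group is $\sum_i\prod_{l\ne i}(x_i-x_l)^{-1}\partial_{x_i}$. It has very negative degree and only simple poles. Comparing its degree with its order along the mirrors is a technique from the theory of reflection multi-arrangements~\cite{Ter,HMRS}. We apply it to the dual one-form, restricted to a line. Part (i) below also follows from Ungar's theorem.

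\begin{lemma}\label{lem:planar}
Consider a planar set made of $\mu\ge2$ points on a line $L$ and $a\ge1$ points off $L$, no two of the latter on a line parallel to $L$. Let $m$ be the number of its directions other than that of $L$. Then
\begin{enumerate}[(i)]
\item $m\ge a+\mu-2$;
\item $m\ge a+\mu-1$ if $\mu$ is even, or if the $a$ points lie on one side of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k:=a+\mu$. Choose coordinates in which the points are $(\xi_i,y_i)$, the line $L$ is $\{\xi=0\}$, and the $y_i$ are distinct. Number the points so that $\xi_1,\dots,\xi_a\neq0$. Put $x_i(s):=\xi_i+sy_i$ and, for $0\le j\le\mu-2$,
\[
\omega_j(s):=\sum_{i=1}^k\frac{y_i\,x_i(s)^j}{\prod_{l\ne i}\big(x_i(s)-x_l(s)\big)} .
\]
The values $s_0$ at which two of the $x_i$ coincide correspond to the $m+1$ directions. Near such a value,
\[
(s-s_0)\,\omega_j(s)=\sum_c\frac1{2\pi\sqrt{-1}}\oint\frac{(T-c)\,T^j}{\prod_l(T-x_l(s))}\,dT,
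\]
where $c$ runs over the distinct numbers $x_i(s_0)$ and each integral is over a small circle about $c$. So $\omega_j$ has only simple poles, and at most $m+1$ of them.

Since $j+1\le k-2$, we have $\sum_iy_i^{j+1}/\prod_{l\neq i}(y_i-y_l)=0$. Hence $\omega_j(s)=O(s^{j-k})$ at infinity. If $\omega_j\ne0$, it follows that $m+1\ge k-j$.

At $s_0=0$ only $c=0$ contributes to the residue, which equals
\[
\frac{h_{\mu-2-j}(1/\xi_1,\dots,1/\xi_a)}{\prod_{l\le a}(-\xi_l)} .
\]
Here $h_q$ is the complete homogeneous symmetric polynomial. It does not vanish if its arguments have a common sign. For even $q$ it is positive at every non-zero real vector, because $q!\,h_q(u)$ is the $q$-th moment of $\sum u_lE_l$ for independent standard exponential variables $E_l$. So we may take $j=0$ in case (ii), and $j=1$ if $\mu$ is odd.
\end{proof}

The next inequality drives the induction.

\begin{proposition}\label{prop:gain}
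For every flat $W\subset\R^{d-1}$ with $w(W)\ge1$,
\[
D(X)\ \ge\ D(P)+|P|+t_P(W)\,\big(w(W)-2\big).
\]
In particular, taking $W=\R^{d-1}$, we have $D(X)\ge D(P)+|P|$.
\end{proposition}

\begin{proof}
Put $g(\sigma):=m(\sigma)-1\ge0$, so that $D(X)=1+D(P)+\sum_\sigma g(\sigma)$. Let $w(b)\ge1$, and suppose that the line through $b$ in direction $\sigma$ contains $\nu\ge1$ other points of $P$. Apply Lemma~\ref{lem:planar} to the fibre over $b$ together with one point from each of the other $\nu$ fibres. This gives
\begin{equation}\label{eq:g}
g(\sigma)\ge
\begin{cases}
\nu+w(b)-1&\text{if $w(b)=1$, or if the $\nu$ points lie on one side of $b$,}\\
\nu+w(b)-2&\text{in general.}
\end{cases}
\end{equation}
In particular $g(\sigma)\ge\nu$. Also $g(\sigma)\ge w(b)$, by~\eqref{eq:pair}.

Using any $b\in W$ with $w(b)\ge1$, we see that the directions parallel to $W$ contribute at least $|P\cap W|-1$ to $\sum g$. Let $G$ be a sheet over $W$, and put $Z:=P\cap G\setminus W$. It remains to show that the directions parallel to $G$ but not to $W$ contribute at least $|Z|+w(W)-2$.

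Write $G=\R^u\times\R$ with $W=\R^u\times\{0\}$. For $z=(z',h)\in Z$ and $b\in P\cap W$, identify the direction of $z-b$ with the point $\sigma(z,b):=(z'-b)/h$ of $\R^u$. Order $\R^u$ by a generic linear form. Choose a weighted median $b_0$, that is, a point with $w_0:=w(b_0)\ge1$ such that the weights $w_-$ and $w_+$ of the points of $W$ below and above $b_0$ are both at most $w(W)/2$. Let $\Sigma:=\{\sigma(z,b_0)\mid z\in Z\}$, and let $\nu(\sigma)$ count the points $z$ giving $\sigma$. Thus $\sum_\Sigma\nu(\sigma)=|Z|$.

If $|\Sigma|=1$, fix $z\in Z$. The directions $\sigma(z,b)$ are distinct for distinct $b$, and they contribute at least $(|Z|+w_0-2)+w_-+w_+$, as required.

Suppose that $|\Sigma|\ge2$, and let $\sigma^+$ be the largest element of $\Sigma$. Put
\[
\Gamma^+:=g(\sigma^+)-\nu(\sigma^+)+\sum_{\sigma>\sigma^+}g(\sigma).
\]
Let $\sigma(z,b_0)=\sigma^+$. If $h>0$, then $\sigma(z,b)>\sigma^+$ for all $b<b_0$, so the last sum is at least $w_-$. If $h<0$, it is at least $w_+$. In the first case of~\eqref{eq:g} we get
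\[
\Gamma^+\ge w_0-1+\min(w_-,w_+)\ge w(W)/2-1 .
\]
Otherwise $w_0\ge2$ and both signs of $h$ occur, so that
\[
\Gamma^+\ge w_0-2+\max(w_-,w_+)\ge w(W)/2-1 .
\]
The same holds at the smallest element of $\Sigma$. Since $g\ge\nu$ on the rest of $\Sigma$, the claim follows.
\end{proof}

\subsection{Quoted results}\label{sec:quoted}

We use the following theorems.

\begin{enumerate}[(Q1)]
\item We have $\Delta_2\le0$~\cite{Ung} and $\Delta_3<\infty$~\cite{PPS07}. For $d\ge2$ we have $D(X)\ge dn/48$~\cite{AP}.
\item For $k\ge2$, a set of $N$ points has $O(N^2/k^3+N/k)$ lines with at least $k$ points~\cite{ST}. By dyadic summation, if at most $q$ of the points are collinear, then $O(N^2/M+Nq)$ pairs lie on lines with at least $M$ points.
\item If every line misses at least $k$ of $N$ points, then they span $\Omega(Nk)$ lines~\cite{Beck}.
\item For each $c>0$ there is $c'>0$ with the following property. If $S\subset\R$ has $n$ elements and $cn$ lines each contain at least $cn$ points of $S\times S$, then $c'n$ of these lines are parallel or concurrent~\cite{El}.
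\item If $X$ has $\Omega(n^3)$ solutions of $x-x'=y-y'$, then it has a subset $A$ with $|A|=\Omega(n)$ and $|A+A|=O(n)$. Such a set $A$ lies in a proper generalized arithmetic progression of rank $O(1)$ and size $O(n)$. These are the theorems of Balog--Szemer\'edi and Freiman; see~\cite[Ch.~2 and~5]{TV}.
\item Let finitely many non-zero vectors in $\R^r$ have positive weights $\gamma_i$ with sum $1$. Suppose that each proper non-zero subspace $E$ has weight less than $(\dim E)/r$. Then, after an invertible linear map and rescaling to unit vectors $v_i$, we have $\sum\gamma_iv_iv_i^{\mathsf T}=I/r$~\cite{Bar}.
\item Let $R$ be a finite non-empty subset of a product of $s$ sets, and let $R_i$ be its image on forgetting the $i$-th factor. Then $\prod|R_i|\ge|R|^{s-1}$~\cite{LW}.
\end{enumerate}
By generic projection, (Q2) and (Q3) hold in real affine and projective spaces of any dimension.

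\section{Proof of Theorem~\ref{thm:main1}}\label{sec:proof1}

In this section $d$ is fixed and $X$ runs through a sequence of sets with $n=|X|\to\infty$. We pass to subsequences freely, and implied constants may depend on the sequence. We shall prove the following stability statement.

\begin{theorem}\label{thm:stab}
Let $d\ge3$, and suppose that $\Delta_j<\infty$ for all $j<d$. There is no sequence of sets $X\subset\R^d$ such that
\begin{enumerate}[(i)]
\item the largest number of collinear points of $X$ is $o(n)$;
\item for some fixed $\eta\in(0,1)$, every hyperplane misses at least $\eta n$ points of $X$;
\item $D(X)\le(d-1+o(1))\,n$.
\end{enumerate}
\end{theorem}

We first derive the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Theorem~\ref{thm:main2}, it suffices to show that each $\Delta_d$ is finite. This is clear for $d=1$, and it is (Q1) for $d=2,3$. Let $d\ge4$ be minimal with $\Delta_d=\infty$, and take spanning sets with $F(d,n)-D(X)\to\infty$. Then $n\to\infty$ and $D(X)\le(d-1)n$.

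For a direction of excess $\eps$, Proposition~\ref{prop:gain} and~\eqref{eq:F} give
\[
F(d,n)-D(X)\le\Delta_{d-1}+(d-1)(\eps-2).
\]
So the least excess tends to infinity. If lines $L$ contained $\Omega(n)$ points along a subsequence, then $t_X(L)$ would be bounded by~\eqref{eq:sheets}, contradicting Lemma~\ref{lem:few}(ii). So lines contain $o(n)$ points.

Let $u$ be least such that, along some subsequence, there are flats $U$ of dimension $u$ containing $(1-o(1))n$ points of $X$. Pass to that subsequence. We have $u\ge2$, and by minimality every hyperplane of $U$ misses $\Omega(n)$ points of $X\cap U$.

If $u=2$, then Lemma~\ref{lem:few}(i) gives $t_X(U)\ge d-1$. By~\eqref{eq:sheets} and Ungar's theorem, $D(X)\ge(d-o(1))n$, a contradiction. If $u\ge3$, then $t_X(U)\ge d-u$ and~\eqref{eq:sheets} give $D(X\cap U)\le(u-1+o(1))n$. This contradicts Theorem~\ref{thm:stab} in dimension $u$.
\end{proof}

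\subsection{Homotheties}

We begin by extracting additive structure. The passage from homotheties to rich lines in a grid follows Elekes~\cite{El}.

\begin{proposition}\label{prop:additive}
Suppose that $D(X)=O(n)$, that lines contain $o(n)$ points of $X$, and that every plane misses $\Omega(n)$ points of $X$. Then
\begin{enumerate}[(i)]
\item there are $A\subset X$ with $|A|=\Omega(n)$ and $|A+A|=O(n)$, and a line on which the number of points of $A$ tends to infinity;
\item $\Omega(n^2)$ pairs of points of $X$ lie on lines with at least three points of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let every plane miss at least $\eta n$ points. By (Q2) there is a constant $M$ such that, for at least half of the points $x\in X$, at most $\eta n/2$ other points lie on lines through $x$ with $M$ or more points. Fix such an $x$, and regard the remaining connecting lines through $x$ as points of a projective space. Every plane through $x$ fails to contain at least $\eta n/(2M)$ of them. By (Q3), $X$ spans $\Omega(n^2)$ planes through $x$.

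Call a two-dimensional linear subspace crowded if it contains more than $M'$ directions of $X$. There are at most $D(X)^2/M'^2$ crowded subspaces. So, for a large constant $M'$, there are $\Omega(n^3)$ non-collinear triples $(x,y,z)$ whose plane is not parallel to a crowded subspace. Call these triples good. By Cauchy--Schwarz, there are $\Omega(n^4)$ quadruples $(x,y,z,z')$ for which both $(x,y,z)$ and $(x,y,z')$ are good.

By a homothety we mean a map $g(x)=\rho x+v$ with $\rho\ne0$. A triangle is determined up to homothety by the directions of its sides. Hence the quadruples fall into at most $D(X)^3M'^2=O(n^3)$ homothety classes. Put $r(g):=|X\cap g^{-1}X|$. Applying Cauchy--Schwarz again, we get
\[
\sum_{g:\ r(g)\ge2}r(g)^4=\Omega(n^5).
\]
Let $\lambda$ be a generic linear form. The homotheties in this sum give distinct lines $y=\rho x+\lambda(v)$, each with at least $r(g)$ points of $\lambda(X)\times\lambda(X)$. By (Q2), there are $O(n^4/k^3)$ of them with $r(g)\ge k$, for $2\le k\le n$. So those with $r(g)\le\theta n$ contribute $O(\theta n^5)$ to the sum. Taking $\theta$ small, we find $\Omega(n)$ homotheties with $r(g)=\Omega(n)$. By (Q4), $\Omega(n)$ of their lines are parallel or concurrent.

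In the concurrent case the ratios $\rho$ are distinct and, as $\lambda$ is generic, the points $(\rho,v)$ are collinear. Thus $g(x)=q+\rho(x-p)$ for fixed $p$ and $q$. By averaging, some $x\in X\setminus\{p\}$ has $g(x)\in X$ for $\Omega(n)$ of these $g$. This gives $\Omega(n)$ collinear points, which is excluded.

So the ratios have a common value $\rho$, and $y-y'=\rho(x-x')$ has $\Omega(n^3)$ solutions in $X$. By Cauchy--Schwarz, so does $y-y'=x-x'$. Now (Q5) yields $A$ and a proper progression
\[
Q=\Big\{a_0+\sum_{i=1}^{k} n_iv_i\ \Big|\ 0\le n_i<L_i\Big\}\supset A,\qquad k=O(1),\quad |Q|=O(n).
\]
The largest $L_i$ tends to infinity, and some line parallel to that $v_i$ has $\Omega(L_i)$ points of $A$. This proves (i).

For (ii), take a constant integer $H\ge2^{k+2}|Q|/|A|$. There are $\Omega(n)$ non-zero vectors $v=\sum n_iv_i$ with $0\le n_i<L_i/H$. For each of them, the $H$ sets $A+jv$, $0\le j<H$, lie in a set of size at most $2^k|Q|$. So at least $|A|/2$ points $x$ belong to three or more of these sets. Each such $(x,v)$ gives a pair $x-jv,\ x-j'v$ of the required kind, and each pair arises at most $H^2$ times.
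\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}

Suppose that such a sequence exists. Project along the direction of the line in Proposition~\ref{prop:additive}(i). Put $e:=d-1$ and $\mu:=\max_b\mu(b)$. Then $\mu\to\infty$ and $\mu=o(n)$. Consider the layers
\[
Y_j:=\{b\in P\mid\mu(b)\ge j\},\qquad\sum_{j=1}^\mu|Y_j|=n,
\]
and let $J$ be the largest index for which $Y_J$ spans $\R^e$. By hypothesis, there is a constant $C_0$ such that
\begin{equation}\label{eq:lower}
D(Y)\ge(\dim Y-1)|Y|-C_0\qquad\text{for all finite non-empty }Y\subset\R^e,
\end{equation}
where $\dim Y$ is the dimension of the affine span.

Write $t(b):=t_P(\{b\})$ for the number of connecting lines of $P$ through $b$. By~\eqref{eq:pair},
\begin{equation}\label{eq:tb}
t(b)\,\mu(b)\le D(X)=O(n).
\end{equation}
Fix $b_0$ with $\mu(b_0)=\mu$. Let $\Sigma$ be the set of directions of the connecting lines through $b_0$, and put $t:=|\Sigma|$, so that $t=o(n)$. If $\ell$ is such a line, with direction $\sigma$, then Ungar's theorem in the plane $\pi^{-1}(\ell)$ gives $m(\sigma)\ge\mu(\ell)-2$. Therefore
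\begin{equation}\label{eq:pencil}
\sum_{\sigma\in\Sigma}m(\sigma)\ \ge\ n-\mu+t(\mu-2).
\end{equation}

\medskip\noindent
\emph{Step 1: $\sum_{j>J}|Y_j|=o(n)$.}

Let $E_j$ be the number of directions determined by a point of $Y_j$ and another point of $P$. By~\eqref{eq:pair}, each $\sigma$ is counted in at most $m(\sigma)$ of the $E_j$, and each $\sigma\in\Sigma$ is counted exactly $\mu$ times. Together with~\eqref{eq:pencil}, this gives
\begin{equation}\label{eq:single}
D(X)\ \ge\ n-o(n)+\sum_{j=1}^\mu E_j .
\end{equation}
For $j\le J$ we have $E_j\ge(e-1)|Y_j|-C_0$.

Now let $j>J$, and put $Y:=Y_j$ and $u:=\dim Y$. Choose a hyperplane $W\supset Y$ of $\R^e$, spanned by points of $P$ and containing $Y_{J+1}$. Take $e-1-u$ points of $P$ which together with $Y$ span $W$, and join each of them to $Y$. With~\eqref{eq:lower}, this shows that $E_j$ counts at least $(e-2)|Y|-C_0$ directions parallel to $W$.

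Points outside $W$ have $\mu(b)\le J$. So $|P\setminus W|\ge\eta n/J\ge\eta|Y|$. Choose a set $Z$ of $a:=\lceil\eta|Y|/2\rceil$ points of $P$ on one side of $W$. The line through two points of $Z$ meets $Y$ at most once. As $a\le|Y|$, some $b\in Y$ lies on the lines of at most $(a-1)/2$ pairs, and so sees $Z$ in at least $a/2$ directions. Order the directions as in the proof of Proposition~\ref{prop:gain}, with all heights $h$ positive. The points of $Y$ below $b$ give directions above the largest one seen from $b$, and the points above $b$ give directions below the smallest. This yields $a/2+|Y|-1$ directions not parallel to $W$. Hence
\[
E_j\ge(e-1+\eta/4)\,|Y_j|-C_0-1 .
\]
Now~\eqref{eq:single} gives $D(X)\ge(d-1)n+\frac\eta4\sum_{j>J}|Y_j|-o(n)$, and the claim follows from (iii).

\medskip\noindent
\emph{Step 2: $|P|=o(n)$.}

Let $\mu_A$ be the largest number of points of $A$ in a fibre, so that $\mu_A\to\infty$. Then $|\pi(A)|\le|A+A|/\mu_A=O(n/\mu_A)$. So there is a set $B\subset P$ of size $N=\Theta(n/\mu_A)=o(n)$, each of whose fibres has $\Omega(\mu_A)$ points. By~\eqref{eq:tb}, $t(b)=O(N)$ for $b\in B$.

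For a connecting line $\ell$ of $P$ that meets $B$, put $\beta_\ell:=|B\cap\ell|$ and $p_\ell:=|P\cap\ell|$. Then $\sum\beta_\ell=O(N^2)$, and hence $\sum\beta_\ell^2=O(N^2)$. Let $q$ be the largest number of collinear points of $P$. Separating the lines with $p_\ell<M$ and using Cauchy--Schwarz and (Q2) for the others, we get
\[
N(|P|-1)\le\sum_\ell\beta_\ell p_\ell=O(MN^2)+O\Big(N\sqrt{n^2/M+nq}\Big).
\]
Suppose that $|P|=\Omega(n)$ along a subsequence. Taking for $M$ a large constant, we find $q=\Omega(n)$. By~\eqref{eq:tb}, $\mu(b)$ is bounded for $b$ outside a line with $q$ points. Since $e\ge2$, it follows that $J$ is bounded. But then
\[
\sum_{j>J}|Y_j|\ge\sum_{b\in B}(\mu(b)-J)=\Omega(n),
\]
contrary to Step 1.

\medskip\noindent
\emph{Step 3: $d=3$.}

Put $D_j:=D(Y_j)$. If $Y_j$ determines $\sigma$, then $m(\sigma)\ge2(j-1)$ by~\eqref{eq:pair}. So, by~\eqref{eq:lower} and the first two steps,
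\[
D(X)\ge2\sum_{j\ge2}D_j\ge(2(d-2)-o(1))\,n .
\]
By (iii), this forces $d=3$.

\medskip\noindent
\emph{Step 4: the case $d=3$.}

Use the estimate of Step 3 for $\sigma\notin\Sigma$, and~\eqref{eq:pencil} for $\sigma\in\Sigma$. Since $t+2\max(D_j-t,0)=D_j+|D_j-t|$, we obtain
\begin{equation}\label{eq:double}
D(X)\ \ge\ n-\mu-t+\sum_{j=2}^\mu\big(D_j+|D_j-t|\big).
\end{equation}
We have $D_j\ge|Y_j|-1$ for $j\le J$, and $D(X)\le(2+o(1))n$. With Steps 1 and 2, this shows that $\sum_{j\ge2}|D_j-t|$ and $\sum_{j\ge2}\big|D_j-|Y_j|\big|$ are both $o(n)$. Therefore
\[
\sum_{j=1}^\mu\big||Y_j|-t\big|=o(n),
\]
and in particular $t\mu=(1+o(1))n$. As $|Y_j|$ is non-increasing, there is $\mu'=(1-o(1))\mu$ with $N':=|Y_{\mu'}|\ge(1-o(1))t$.

Let $X'$ consist of $\mu'$ points from each fibre over $Y':=Y_{\mu'}$. Then $|X'|=N'\mu'=(1-o(1))n$. So $X'$ again satisfies (i)--(iii), with a smaller $\eta$, and $Y'$ is not collinear. The inequality~\eqref{eq:double} applies to $X'$ with any $b\in Y'$ in place of $b_0$. Writing $t'(b):=t_{Y'}(\{b\})$, it gives
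\[
(2+o(1))\,n\ \ge\ n+\mu'\big(2N'-t'(b)\big)-o(n).
\]
Thus $t'(b)\ge(1-o(1))N'$, uniformly in $b$. At most $2(N'-1-t'(b))$ other points of $Y'$ lie on lines through $b$ with three or more points. So only $o(N'^2)$ pairs of $Y'$ lie on such lines. Since $X'$ has only $o(n^2)$ pairs in a common fibre, only $o(n^2)$ pairs of $X'$ lie on lines with three or more points. This contradicts Proposition~\ref{prop:additive}(ii) for $X'$. \qed

\section{Proof of Theorem~\ref{thm:main2}}\label{sec:proof2}

In this section we show that, in large dimension, a direction of least excess can always be used for the induction.

\begin{theorem}\label{thm:good}
There is an integer $d_0$ with the following property. If $d\ge d_0$ and $X$ spans $\R^d$, then the projection $P$ of $X$ along a direction of least excess $\eps$ satisfies
\[
D(X)\ \ge\ D(P)+|P|+(d-1)(\eps-2).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
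The set $P$ spans $\R^{d-1}$ and has $n-\eps$ points. By Theorem~\ref{thm:good} and~\eqref{eq:F}, we have $F(d,n)-D(X)\le F(d-1,|P|)-D(P)\le\Delta_{d-1}$.
\end{proof}

By Proposition~\ref{prop:gain}, we need a flat that has both large weight and many sheets. To find one we work projectively. Thus points are one-dimensional subspaces, flats are linear subspaces, and the \emph{rank} of a flat or of a set is its linear dimension. For a flat $A$, the \emph{$A$-class} of a point $x$ outside $A$ is $A+x$. The number of $A$-classes met by $P$ is $t_P(A)$.

\subsection{A weighted Sylvester--Gallai estimate}

Isotropic position was applied to collinear triples by Dvir, Saraf and Wigderson~\cite{DSW}. A related use of their rank bounds, to find projections with few collisions, appears in~\cite{AP}. We need a version with weights.

Let $S$ be a finite set of points with positive weights $\gamma$, of total at most $1$. Call a pair of distinct points $x,y\in S$ \emph{covered} if their line contains a third point $z\in S$ with $\gamma(z)\ge\max(\gamma(x),\gamma(y))$.

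\begin{lemma}\label{lem:SG}
Let $r\ge3$, and suppose that every flat of rank less than $r$ has weight less than $1/r$. Then the sum of $\gamma(x)\gamma(y)$ over the ordered covered pairs is at most $48/r$.
\end{lemma}

\begin{proof}
By adding independent points of very small weight in new dimensions, we may assume that the total weight is $1$. Project generically to $\R^r$. This preserves the rank of every subset, up to the cap $r$. So (Q6) gives unit vectors $v_x$ for which the numbers $c_{xy}:=\langle v_x,v_y\rangle^2$ satisfy $\sum_{x,y}\gamma(x)\gamma(y)c_{xy}=1/r$.

Consider a line with at least three points, of weights $\gamma_1\ge\gamma_2\ge\cdots$, and put
\[
\Phi:=\sum_{i<j}\gamma_i\gamma_jc_{ij},\qquad\Psi:=\sum_{2\le i<j}\gamma_i\gamma_j,\qquad s:=\sum_{i\ge2}\gamma_i .
\]
We claim that $\Psi\le16\Phi$. Unit vectors in a plane satisfy $\sum_{i,j}a_ia_jc_{ij}\ge\frac12(\sum a_i)^2$ for all $a_i\ge0$. If $\gamma_2\le s/4$, this gives
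\[
2\Phi\ge s^2/2-\sum_{i\ge2}\gamma_i^2\ge s^2/4\ge\Psi/2 .
\]
If $\gamma_2>s/4$, we use instead its consequence $c_{12}+c_{1j}+c_{2j}\ge3/4$. Multiply by $\gamma_2\gamma_j$ and sum over $j\ge3$. Since $s-\gamma_2\le3\gamma_1$, we get $\frac34\gamma_2(s-\gamma_2)\le3\Phi$. Hence $\Psi\le s(s-\gamma_2)\le16\Phi$.

A pair $\{1,j\}$ with $j\ge3$ is covered only if $\gamma_1=\gamma_2$, and $\{1,2\}$ is covered only if $\gamma_1=\gamma_3$. So the unordered covered pairs on the line have weight at most $3\Psi\le48\Phi$. Finally, the sum of $2\Phi$ over all lines is at most $1/r$.
\end{proof}

\begin{lemma}\label{lem:iterate}
Let $q\ge1$ and $r\ge13000q$. Suppose that every flat of rank less than $r+q$ has weight less than $1/r$, and that the points of minimum weight have total weight at least $1/8$. Then there is a flat $A$ of rank $q$, spanned by points of minimum weight, such that after points of total weight at most $1/16$ are discarded, the remaining points lie outside $A$ and in distinct $A$-classes.
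\end{lemma}

\begin{proof}
We project from one point at a time. At each stage the surviving points keep their weights, and Lemma~\ref{lem:SG} applies to their images. As long as the discarded weight is at most $1/16$, the surviving points of minimum weight have total weight at least $1/16$. So one of them, $y$, forms covered pairs with points of total weight at most $768/r$.

On each line through $y$, keep a heaviest point other than $y$, and discard the others. Each of these forms a covered pair with $y$, because $y$ has minimum weight. Discard $y$ as well, and project from it. The loss is at most $769/r$ in each stage, and $769q/r\le1/16$.
\end{proof}

\subsection{Flats with many sheets}

We use two simple facts. First, if $A\cap B=0$ and $x$ lies outside $A+B$, then $(A+x)\cap(B+x)=x$. So
\begin{equation}\label{eq:indep}
\text{a point outside $A+B$ is determined by its $A$-class and its $B$-class.}
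\end{equation}
Second, let $A=A_1\oplus\dots\oplus A_s$, and let $P'\subset P$ be a set outside $A$ with at most $h$ points in each $A$-class. Then
\begin{equation}\label{eq:LW}
\max_i\,t_P(A_i)\ \ge\ |P'|\,h^{-1/s}.
\end{equation}
Indeed, the points of one $A$-class form an affine space over $A_1\times\dots\times A_s$. By (Q7) and the inequality of the means, a subset $R$ of it meets at least $|R|^{1-1/s}\ge|R|h^{-1/s}$ of the $A_i$-classes, on average over $i$. Summing over the $A$-classes gives~\eqref{eq:LW}.

\begin{proposition}\label{prop:sheets}
Let $K$ and $s$ be positive integers, and put $p:=32K^2$, $q:=ps$ and $r:=13000q$. Let $Y\subset P$ be finite sets of points, with $Y$ of rank at least $5r^2$. Then there is a flat $W$, spanned by points of $Y$, with $|Y\cap W|\ge4$ and
\[
t_P(W)\,|Y\cap W|\ \ge\ K\,|P|\,\rho^{-1/s},\qquad\text{where }\rho:=|P|/|Y| .
\]
\end{proposition}

\begin{proof}
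For $W$ spanned by $p$ independent points of $Y$, it suffices to show that
\begin{equation}\label{eq:target}
t_P(W)\ge|P|\,\rho^{-1/s}/(32K).
\end{equation}

Suppose that a flat of rank at most $4r^2+q$ contains half of $P$. Choose $p$ points of $Y$ that are independent modulo this flat. Projection from their span $W$ is injective on the flat, so $t_P(W)\ge|P|/2$. We may therefore assume that there is no such flat.

Start with $U=0$. As long as some flat of rank at most $2r$ contains at least $|P|/(2r)$ points of $P\setminus U$, add the span of these points to $U$. This stops after at most $2r$ steps, with $U$ of rank at most $4r^2$. Construct $U'$ from $Y$ in the same way. Put $P_1:=P\setminus U$ and $Y_1:=Y\setminus U'$. By our assumption, $|P_1|\ge|P|/2$.

Suppose next that $|Y\cap U'|\ge|Y|/2$. If $t_P(U')\ge2K\rho$, take $W=U'$. Otherwise choose $q$ points of $Y$ that are independent modulo $U'$. Divide them into $s$ groups of $p$, with spans $A_1,\dots,A_s$ and total span $A$. At least half of $P$ lies outside $A+U'$. By~\eqref{eq:indep}, each $A$-class contains at most $2K\rho$ of these points. So~\eqref{eq:LW} gives~\eqref{eq:target} for some $A_i$.

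We may now assume that $|Y_1|\ge|Y|/2$. Every flat of rank at most $2r$ then contains fewer than $|P_1|/r$ points of $P_1$ and fewer than $|Y_1|/r$ points of $Y_1$. Apply Lemma~\ref{lem:iterate} to $Y_1$ with equal weights $1/|Y_1|$. We obtain a flat $A=A_1\oplus\dots\oplus A_s$, with each $A_i$ spanned by $p$ independent points of $Y_1$. We also obtain a set $Y_2\subset Y_1$ of at least $\frac{15}{16}|Y_1|$ points lying in distinct $A$-classes.

Call an $A$-class \emph{heavy} if it contains at least $2|P_1|/|Y_1|$ points of $P_1$. There are at most $|Y_1|/2$ heavy classes, and every other class has at most $4\rho$ points of $P_1$. If the other classes contain a quarter of $P_1$, then~\eqref{eq:LW} gives $t_P(A_i)\ge\frac18|P|(4\rho)^{-1/s}$ for some $i$, and~\eqref{eq:target} holds.

Otherwise the heavy classes contain at least half of $P_1$, since $A$ itself contains less than a quarter. Regard the classes as points of the quotient by $A$. Give a heavy class with $k$ points of $P_1$ the weight $k/(2|P_1|)$, which is at least $1/|Y_1|$. Give each class that meets $Y_2$ and is not heavy the weight $1/(2|Y_1|)$. The total weight is at most $1$. The classes of the second kind have minimum weight, and their total weight is at least $7/32$. A flat of rank less than $r+p$ in the quotient comes from a flat of rank at most $2r$, so its weight is less than $1/r$.

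Apply Lemma~\ref{lem:iterate} with $p$ in place of $q$. It gives $p$ points of $Y_2$, independent modulo $A$, whose span we call $W$. It also leaves heavy classes of total weight at least $3/16$, which lie outside $A+W$ and are distinct modulo $A+W$. These classes contain at least $\frac38|P_1|$ points. Two of those points with the same $W$-class must have the same $A$-class, so they coincide by~\eqref{eq:indep}. Hence $t_P(W)\ge\frac3{16}|P|$, and~\eqref{eq:target} holds again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}}

Let $d$ be large. If $\eps\le2$, the assertion follows from Proposition~\ref{prop:gain}. So assume that every direction of $X$ has excess at least $3$. By the same proposition, it suffices to find a flat $W\subset\R^{d-1}$ with
\begin{equation}\label{eq:goal}
t_P(W)\,\big(w(W)-2\big)\ \ge\ d\,(\eps-2).
\end{equation}

Suppose first that some flat $W$ of rank at most $d/10$ has $w(W)\ge\frac9{10}\eps$. Its codimension is at least $\frac9{10}d$. Lemma~\ref{lem:few}(i), applied to $\pi^{-1}(W)$, gives $t_P(W)\ge\frac65d$. If $\eps<10$, then $w(W)=\eps$, since weights are integers. If $\eps\ge10$, then $\frac65\big(\frac9{10}\eps-2\big)\ge\eps-2$. In both cases~\eqref{eq:goal} holds.

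Now suppose that every flat of rank at most $d/10$ misses weight more than $\eps/10$. Put $V_k:=\{b\in P\mid w(b)\ge k\}$ for $k\ge1$. The rank of $V_1$ exceeds $d/10$; let $k^*$ be the largest index with this property. The points outside the span of $V_{k^*+1}$ have weights at most $k^*$ and total weight more than $\eps/10$. Hence $\sum_{k\le k^*}|V_k|>\eps/10$. Since $\sum k^{-2}<2$, there is $k\le k^*$ with
\[
|V_k|\ \ge\ \frac{\eps}{20k^2}.
\]

The excesses of all directions add up to at most $\binom n2$, and $D(X)\ge dn/48$ by (Q1). As $\eps$ is the least excess, $\eps\le24n/d$. For $d\ge48$ it follows that $|P|\ge n/2\ge d\eps/48$.

Apply Proposition~\ref{prop:sheets} to $V_k\subset P$ with $K=192$ and $s=\lceil\log_2d\rceil$. It requires a rank of order $(\log d)^2$, and $V_k$ has rank greater than $d/10$, so it applies once $d$ exceeds an absolute constant $d_0$. The resulting flat satisfies $w(W)-2\ge\frac k2|V_k\cap W|$. Using $s\ge2$ and $d^{1/s}\le2$, we conclude that
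\[
t_P(W)\big(w(W)-2\big)\ \ge\ 96\,k\,|P|^{1-1/s}\Big(\frac{\eps}{20k^2}\Big)^{1/s}\ \ge\ 2d\eps\,\Big(\frac{48}{20d}\Big)^{1/s}\ \ge\ d\eps .
\]
This proves~\eqref{eq:goal}. \qed

\end{document}
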